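\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Hess}{{\rm Hess}\,}

\begin{document}
\title{Classification of three-manifolds with asymptotically flat metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C20; Secondary: 53C23, 57K30}
\keywords{Asymptotic curvature, graph manifolds, cone at infinity}

\begin{abstract}
We prove that an orientable open $3$-manifold carries a complete metric with
curvature $o(r^{-2})$ if and only if it is a graph manifold outside a compact
set. No other such manifold has quadratic curvature decay with a small
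constant. This answers a gap question of Petrunin and Tuschmann for orientable
$3$-manifolds. For every $n\ge3$, we also construct an asymptotically flat
metric on $\R^n$ with volume growth $o(r^2)$ and without cone structure at
infinity.
\end{abstract}
\maketitle

\section{Introduction}

In \cite[Question 2]{PT}, Petrunin and Tuschmann asked \textit{whether a
manifold with sufficiently small asymptotic curvature must admit an
asymptotically flat metric}. Here the asymptotic curvature of a complete
noncompact manifold $(M^n,g)$ is
$$A(M,g)=\limsup_{x\to\infty}\ r(x)^2|K|(x),$$
where $r$ is the distance from a fixed point $p$ and $|K|(x)$ is the largest
absolute value of a sectional curvature at $x$. The metric is
\textit{asymptotically flat} if $A(M,g)=0$. Gromov observed that every open
manifold has a metric with $A\le C(n)$ (cf. \cite{G2,LS}). In dimension two,
the question is settled by a theorem of Abresch \cite[Theorem C]{Ab}. Let
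$\kappa$ be a positive nonincreasing function with
\begin{align}\label{div}
\int_1^\infty\frac{\kappa(s)}{s}\,ds=\infty.
\end{align}
Then every open surface has a complete metric such that
\begin{align}\label{decay}
|K|\le\frac{\kappa(r)}{r^2}\quad\text{outside a compact set}.
\end{align}

We treat the next dimension, where topological obstructions appear. Let $P$ be
a pair of pants. The manifolds $P\times T^{n-2}$ and $D^2\times T^{n-2}$ will be
called \textit{blocks}. We say that $M^n$ is a \textit{graph manifold at
infinity} if it is the union of a compact domain $M_0$ bounded by tori and a
locally finite family of blocks, glued along boundary tori by affine maps. For
an orientable $3$-manifold, this means that the complement of a compact set is a
locally finite union, along tori, of compact graph manifolds in the sense of
Waldhausen \cite{Wa}. All manifolds are connected, and may have infinite
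topological type.

\begin{theo}\label{main}
There is a constant $\epsilon_0>0$ such that the following are equivalent for
every orientable open $3$-manifold $M$.

(i) $M$ admits a complete metric with $A(M,g)\le\epsilon_0$.

(ii) $M$ admits a complete asymptotically flat metric.

(iii) For every $\kappa$ as in (\ref{div}), $M$ admits a complete metric which
satisfies (\ref{decay}).

(iv) $M$ is a graph manifold at infinity.
\end{theo}

\begin{cor}\label{gap}
The question of Petrunin and Tuschmann has an affirmative answer for orientable
$3$-manifolds.
\end{cor}

Condition (iv) is a real restriction (cf. Remark \ref{example}). We make no
claim about the gap question for nonorientable manifolds or for $n\ge4$.

The known structure theory of asymptotically flat manifolds assumes a
\textit{cone structure at infinity}. This means that $(M,\lambda^{-2}g,p)$
converges to a metric cone as $\lambda\to\infty$. By work of Kasue \cite{Ka}, it
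holds whenever (\ref{decay}) is satisfied and the integral in (\ref{div}) is
finite (see also \cite{CL}). Petrunin and Tuschmann proved in
\cite[Theorem A]{PT} that an asymptotically flat manifold with cone structure at
infinity has finite topological type. They also proved that the cone of a simply
connected end is $\R^n$, except that $\R^3$ and the half-plane are allowed when
$n=4$. Li and Sun \cite{LiS} later excluded the half-plane.

The examples without cone structure given in \cite{PT} are products of Abresch's
surfaces with tori, and their ends are not simply connected. As far as we know,
it has been open whether a simply connected end forces a cone structure. We show
that it does not, even on Euclidean space.

\begin{theo}\label{euclid}
Let $n\ge3$, and let $\kappa$ be as in (\ref{div}). Then $\R^n$ admits a
complete metric $g$ which satisfies (\ref{decay}) and has the following
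properties.

(i) $\vol\,B(p,r)=o(r^2)$ as $r\to\infty$.

(ii) For some $\lambda_j\to\infty$, the spaces $(\R^n,\lambda_j^{-2}g,p)$
converge to a half-line.

\noindent If $\kappa(s)\to0$, then $g$ is asymptotically flat and has no cone
structure at infinity.
\end{theo}

By the results just quoted, the condition (\ref{div}) is sharp in both theorems.
Lott and Shen \cite{LS} studied quadratic curvature decay together with slow
volume growth, but there the constant $A$ is not required to be small.

Let us explain the method. In their work on steady Ricci solitons, Deng and Zhu
\cite{DZ} study one rescaled level set at a time. They lift the metric by the
exponential map, so that noncollapsing is not needed. They spread a local
rigidity statement over the level set by a diameter bound, and then compare the
result with its topology by Gromov's almost flat theorem \cite{G1}. (Local covers
play a similar role in \cite{PT}.) We apply this scheme to the level sets of $r$.
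The quantity whose smallness gives local rigidity is now the defect in the
Laplacian comparison, as in \cite{CC}. The diameter bound comes from the
Bonnet--Myers theorem, and the Gauss--Bonnet formula replaces Gromov's theorem.
We find that outside finitely many spherical ends the manifold collapses. This
gives (i)$\Rightarrow$(iv). For ends with large volume growth, compare Lott
\cite{Lo}.

In \cite{DZ,PT}, an almost flat level set is a contradiction, because the level
sets are simply connected. Once $r$ has critical points this obstruction is lost,
and we show that every block can be attached to a flat level torus. The
difficulty is the block $D^2\times T^{n-2}$, since a torus at distance $R$ can be
closed off directly only along a curve much longer than $R$. We overcome it by
splitting the torus in two and filling both exits along long curves with opposite
twists (cf. Lemma \ref{block}).

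Section 2 contains the construction of metrics. Section 3 gives the diameter and
volume estimates of level sets. We prove Theorem \ref{main} in Section 4 and
Theorem \ref{euclid} in Section 5.

\section{Preliminaries and model metrics}

In this section $n\ge3$ and $\kappa$ is as in (\ref{div}). We may assume that
$\kappa\le1$. Replacing $\kappa(s)$ by a smooth average of its values on
$[s,2s]$, we may also assume that it is smooth. Put $q(s)=\kappa(s)s^{-2}$, which
is decreasing. A flat metric on a torus always means a translation invariant one.

\begin{defi}
Let $W$ be a compact manifold bounded by tori. One of them, $T$, is called the
entrance, and the others are exits. For $R\ge1$, a metric on $W$ is
$R$-admissible if it is a product with flat cross-section near each boundary
torus, the product collar of $T$ has length at least $1$, and
$$|K|(x)\le q\big(R+d(x,T)\big),\quad\forall~x\in W.$$
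\end{defi}

Suppose that $W$ is $R$-admissible and $R'\ge R+\max_W d(\cdot,T)$. If the
entrance of an $R'$-admissible manifold is glued isometrically to an exit of $W$,
then the union is $R$-admissible.

\begin{lem}\label{cylinder}
For any $R\ge1$ and any flat metrics $G_0,G_1$ on $T^{n-1}$, there is an
$R$-admissible metric $d\rho^2+G(\rho)$ on a cylinder with entrance metric $G_0$
and exit metric $G_1$. The volume of $G(\rho)$ is monotone in $\rho$.
\end{lem}

\begin{proof}
Choose linear coordinates with $G_0=\sum dx_i^2$ and
$G_1=\sum e^{2\lambda_i}dx_i^2$. Put $s=R+\rho$ and
$G=\sum e^{2\lambda_i\tau(s)}dx_i^2$. Then $|K|\le C(|\tau''|+\tau'^2)$, where
$C$ depends on the $\lambda_i$.

Let $\tau=0$ on $[R,2R]$. On $[2^jR,2^{j+1}R]$, $j\ge1$, let $\tau$ increase by
$c\,\kappa(2^{j+1}R)$ along a rescaled copy of a fixed smooth step function. If
$c$ is small, then $|K|\le q(s)$. By (\ref{div}) the increments have infinite
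sum. So, after reducing the last one, we reach $\tau=1$ in finitely many steps.
\end{proof}

The next lemma is the basic step of Abresch's construction for surfaces. We give
a proof because its explicit form is used in Section 5.

\begin{lem}\label{pants}
For any $R\ge1$, there is an $R$-admissible metric on $P$ whose entrance has
length $2\pi$. Its product with any flat metric on $T^{n-2}$ is $R$-admissible.
\end{lem}

\begin{proof}
Let $\chi$ be a smooth nondecreasing function which is $0$ on $(-\infty,0]$ and
$1$ on $[1,\infty)$. For $b\ge1$, solve
$$f''=\chi(\rho-1)\chi(b-\rho)\,q(R+\rho)f,\qquad f(0)=1,\quad f'(0)=0.$$
Then $f$ is convex, and it is linear for $\rho\ge b$. Its final slope $\sigma(b)$
is continuous in $b$, and $\sigma(1)=0$.

The solution $f_\infty$ without the factor $\chi(b-\rho)$ satisfies
$f_\infty\ge c(R+\rho)$ for some $c>0$. So $f'_\infty\to\infty$ by (\ref{div}),
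and $\sigma(b)\ge f'_\infty(b-1)\to\infty$. Choose $b$ with $\sigma(b)=1$, and
put $\rho_1=b+1$, $f_1=f(\rho_1)$. Then
\begin{align}\label{f}
1\le f(\rho)\le1+\rho.
\end{align}

The annulus $[0,\rho_1]\times S^1$ with the metric $d\rho^2+f^2d\theta^2$ has
$|K|\le q(R+\rho)$. Near $\rho=\rho_1$ it is a Euclidean annulus of outer radius
$f_1$. Hence it glues smoothly to the complement of a disc of radius $f_1$ in the
middle of the flat cylinder $[-3f_1,3f_1]\times(\R/4f_1\Z)$. This is the required
metric on $P$.
\end{proof}

Let $\gamma$ be a primitive vector in the lattice of a torus $T$. To
\textit{fill $T$ along $\gamma$} is to collapse the orbits of the circle subgroup
determined by $\gamma$. The following is a flat analogue of the Gromov--Thurston
filling (cf. \cite{BH}).

\begin{lem}\label{cap}
For any $R\ge1$, there is $\ell_0$ with the following property. If $T$ is flat
and $\gamma$ has length $\ell\ge\ell_0$, then $T\times[0,1]$, filled along
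$\gamma$ at one end, has an $R$-admissible metric with entrance $T$. Its
cross-sections have volume at most $\vol(T)$.
\end{lem}

\begin{proof}
Take orthonormal linear coordinates $(x,z)$ with $\gamma=\ell\,\partial_x$. Let
$w$ be a concave function with $w=1$ on $[0,1]$, $w'=-2\pi/\ell$ on $[2,\infty)$
and $|w''|\le C/\ell$. Consider
$$d\rho^2+w(\rho)^2dx^2+|dz|^2$$
up to the zero of $w$. There the orbits of $\gamma$ close up with angle $2\pi$,
so the metric is smooth. It is flat unless $1\le\rho\le2$. On this interval
$|K|=|w''|/w\le 2C/\ell\le q(R+2)$ when $\ell$ is large.
\end{proof}

Now we remove the restriction on the length of $\gamma$.

\begin{lem}\label{block}
Let $T$ be a boundary torus of a block. For any flat metric on $T$ and any
$R\ge1$, the block has an $R$-admissible metric with this entrance.
\end{lem}

\begin{proof}
By Lemma \ref{cylinder}, we may assume that $T$ is the product of a circle of
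length $2\pi$ and a flat $T^{n-2}$. For $P\times T^{n-2}$ we then use Lemma
\ref{pants}.

For $D^2\times T^{n-2}$, write $P=D^2\setminus{\rm int}(D_1\cup D_2)$. Let
$b_i=\partial D_i$, oriented counterclockwise. Give $P\times T^{n-2}$ the metric
of Lemma \ref{pants}, with entrance $\partial D^2\times T^{n-2}$, and put
$R'=R+\max d(\cdot,T)$. Fix a nonzero $e\in\Z^{n-2}$. The classes
$$\gamma_1=b_1+Ne,\qquad \gamma_2=b_2-Ne$$
are primitive in the two exits and have length at least $N|e|$. Neither $R'$ nor
the exit metrics depend on $N$. So for large $N$, Lemma \ref{cap} fills the exits
along $\gamma_1$ and $\gamma_2$ with $R'$-admissible metrics. The result is
$R$-admissible.

It remains to identify the manifold. Choose a smooth map $\omega:P\to\R/\Z$ which
vanishes near $\partial D^2$ and is affine of degree $1$ on $b_1$ and of degree
$-1$ on $b_2$. It exists because the degrees add up to zero. The diffeomorphism
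$$(x,z)\mapsto\big(x,z+N\omega(x)e\big)$$
of $P\times T^{n-2}$ is the identity near the entrance. It is affine on the exits
and takes $b_i$ to $\gamma_i$. Hence it extends to a diffeomorphism from the
filling along $b_1,b_2$, which is $D^2\times T^{n-2}$, to the filling along
$\gamma_1,\gamma_2$.
\end{proof}

\begin{prop}\label{exist}
If $M^n$ is a graph manifold at infinity, then it admits a complete metric which
satisfies (\ref{decay}).
\end{prop}

\begin{proof}
After adding finitely many blocks, we may assume that $M_0$ is nonempty and
connected. Fix $p\in M_0$ and a metric on $M_0$ which is a flat product near the
boundary. The manifold $M$ is built from $M_0$ by a sequence of steps. Each step
either attaches a block along one torus, or joins two existing boundary tori by a
cylinder.

Let $X$ be the compact Riemannian manifold constructed before a given step, and
take $R\ge1+\max_X d(p,\cdot)$. Give the new piece an $R$-admissible metric, by
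Lemma \ref{block} in the first case and by Lemma \ref{cylinder} in the second.
Later steps do not increase distances. So $r\le R+d(\cdot,T)$ on the new piece,
and $|K|\le q(r)$ there.

A curve which leaves every compact set crosses infinitely many disjoint collars
of length $1$. Thus the metric is complete.
\end{proof}

Finally we need a decomposition of $\R^n$. For $n=3$, it comes from the nested
solid tori of \cite{G2,CG1}.

\begin{lem}\label{Rn}
For $n\ge3$, $\R^n$ is a graph manifold at infinity. More precisely, it is an
increasing union of copies $V_j$ of $D^2\times T^{n-2}$, and each
$V_j\setminus{\rm int}\,V_{j-1}$ consists of one block of each kind.
\end{lem}

\begin{proof}
Let $S^1$ act on $S^3$ by rotation about a great circle. The orbit space is a
disc. Take disjoint invariant tubular neighborhoods $C_0$ of the fixed circle and
$C_1,C_2$ of two free orbits, where $C_1$ and $C_2$ are separated by a round
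sphere. The complement of their interiors is $P\times S^1$. The solid torus
$C=S^3\setminus{\rm int}\,C_2$ contains $C_1$ inside a ball.

Identify $C_1$ and $C$ with $D^2\times S^1$, affinely on the boundaries. We get
an embedding $\iota$ of $D^2\times S^1$ into itself, whose complement is
$(P\times S^1)\cup C_0$. By the disc theorem, we can arrange that the image of
$\iota$ lies in ${\rm int}\,D^2\times I$, where $I\subset S^1$ is a proper open
arc.

Let $\iota_k$ be the self-embedding of $D^2\times T^{n-2}$ which applies $\iota$
to the disc and the $k$-th circle, and fixes the other coordinates. Let $M$ be
the union of the $V_j$, where the inclusions run cyclically through
$\iota_1,\dots,\iota_{n-2}$. A composition of $n-2$ consecutive inclusions has
image in ${\rm int}\,D^2\times I^{n-2}$. So every compact subset of $M$ lies in
an open set diffeomorphic to $\R^n$. By the Brown--Stallings theorem \cite{Mi},
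such a manifold is diffeomorphic to $\R^n$.
\end{proof}

\section{Diameter and volume estimates of level sets}

In this section $(M^3,g)$ is complete and orientable, and $A(M,g)<\epsilon\le1$.
Put $t=\log r$ and $h=r^2/2$. For some $R_0>0$,
\begin{align}\label{curv}
|K|\le\epsilon r^{-2}\quad\text{on }\{r\ge R_0\}.
\end{align}
The solution of $j''=\epsilon s^{-2}j$, $j(R_0)=0$, $j'(R_0)=1$ satisfies
$sj'/j\to(1+\sqrt{1+4\epsilon})/2<1+\epsilon$. Apply the Hessian comparison to
the part of a minimal geodesic from $p$ which lies in $\{r\ge R_0\}$. For large
$r$ we get, in the barrier sense,
\begin{align}\label{hess}
\Hess h\le(1+\epsilon)g.
\end{align}
Fix $t_0$ such that (\ref{curv}) and (\ref{hess}) hold on $\{t\ge t_0-200\}$.

On this set, $\mu=3(1+\epsilon)\vol-\Delta h$ is a nonnegative Radon measure. We
use the scale invariant measures
$$\nu=r^{-3}\vol,\qquad m=r^{-3}\mu.$$
Let $\varphi$ be a Lipschitz function with compact support in $\{t\ge t_0\}$
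which is locally a function of $t$, with derivative $\varphi'$. Testing $\mu$
with $r^{-3}\varphi$ and using $|\nabla r|=1$ a.e., we obtain
\begin{align}\label{identity}
\int\varphi\,dm=\int(3\epsilon\varphi+\varphi')\,d\nu.
\end{align}

Let $\hat d$ be the length metric of $r^{-2}g$, with open balls $\hat B(x,\rho)$.
The function $t$ is $1$-Lipschitz for $\hat d$. The Bishop--Gromov inequality on
the balls $B(y,r(y)/2)$ shows that $\nu$ is uniformly doubling at small
$\hat d$-radii. Since $\hat d$ is a length metric, iteration gives a universal
constant $C$ such that
\begin{align}\label{doubling}
\nu(\hat B(x,100))\le C\,\nu(\hat B(x,1/20))\le C^2,\quad\forall~t(x)\ge t_0-50.
\end{align}

\begin{defi}\label{neck}
Let $N$ be the component of $\{|t-t(x)|<\Lambda\}$ which contains $x$. We call
$N$ a $(\Lambda,\zeta)$-neck with center $x$ if the following hold.

(a) $N$ is homeomorphic to $S^2\times(t(x)-\Lambda,t(x)+\Lambda)$, with $t$ as
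the second coordinate, and each level sphere has $\hat d$-diameter at most $4$.

(b) $|\nu(N\cap\{a<t<b\})-4\pi(b-a)|\le\zeta$ for every subinterval $(a,b)$.
\end{defi}

Following a minimal geodesic towards $p$, we see that any two points of a neck
satisfy $\hat d(y,z)\le|t(y)-t(z)|+4$.

\begin{prop}\label{level}
For $1\le\Lambda\le20$ and $\zeta>0$, there is
$\eta=\eta(\Lambda,\zeta)\in(0,1]$ with the following property. If
$\epsilon\le\eta$, $t(x)\ge t_0$ and
$$m(\hat B(x,\Lambda+10))\le\eta\,\nu(\hat B(x,\Lambda+10)),$$
then $x$ is the center of a $(\Lambda,\zeta)$-neck.
\end{prop}

Suppose that $(M_i,x_i)$ satisfy these hypotheses with $\eta_i\to0$. Rescale so
that $r(x_i)=1$, and put $U_i=\hat B(x_i,\Lambda+9)$. On $U_i$, the function $r$
has uniform positive upper and lower bounds, and the curvature tends to zero. The
sets $U_i$ may collapse a priori. We first smooth $h$ on local covers, in the
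manner of \cite{GW}.

\begin{lem}\label{smooth}
There are smooth functions $u_i$ on $U_i$ such that, uniformly on $U_i$,
$$u_i-h\to0,\qquad \Hess u_i-g\to0,\qquad \nabla u_i+r\xi\to0.$$
Here $\xi$ is the initial unit vector of any minimal geodesic to $p$.
\end{lem}

\begin{proof}
Take any $y_i\in U_i$ and any such vectors $\xi_i$ at $y_i$. It suffices to prove
the convergence at $y_i$ along a subsequence. Identify $T_{y_i}M_i$ with $\R^3$,
and assume that $r(y_i)\to\bar r$ and $\xi_i\to\xi$. Pull back the metric by
$\exp_{y_i}$ to the ball $\widetilde B(r(y_i)/2)$. By Rauch's theorem, the lifted
metrics converge uniformly to the Euclidean one.

Put $\delta=r(y_i)/10$. Any two points $z,z'$ of $B(y_i,\delta)$ are joined by a
path through $y_i$ of length less than $2\delta$. Lifting this path, we see that
$z$ has no more preimages in $\widetilde B(\delta)$ than $z'$ has in
$\widetilde B(3\delta)$. Hence the lift of $\mu$ satisfies
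$$\widetilde\mu(\widetilde B(\delta))\le\vol\,\widetilde B(3\delta)\cdot
\frac{\mu(B(y_i,\delta))}{\vol\,B(y_i,\delta)}.$$
The right side tends to $0$, by (\ref{doubling}) and the hypothesis.

The lifts $\widetilde h_i$ subconverge uniformly on the ball of radius
$\bar r/10$ to a function $h_\infty$, and their gradients converge weakly. By
(\ref{hess}), $|v|^2/2-h_\infty$ is convex. By the last estimate, it is harmonic.
So it is affine, and $h_\infty=|v-v_0|^2/2+c$.

We have $h_\infty(s\xi)=(\bar r-s)^2/2$ for small $s\ge0$, which gives
$\langle v_0,\xi\rangle=\bar r$. Since $r$ is $1$-Lipschitz,
$|v_0|=|\nabla h_\infty(0)|\le\bar r$. Therefore
\begin{align}\label{limit}
h_\infty(v)=\tfrac12|v-\bar r\xi|^2.
\end{align}

Fix a smooth function $\beta\ge0$ supported in $[0,e^{-100})$ with $\beta(0)>0$.
Put $c_\beta=\frac12\int_{\R^3}|v|^2\beta(|v|^2)dv\big/\int_{\R^3}\beta(|v|^2)dv$,
and define
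$$u_i(y)=\frac{\int_{T_yM_i}\beta(|v|^2)\,h(\exp_yv)\,d\widetilde V(v)}
{\int_{T_yM_i}\beta(|v|^2)\,d\widetilde V(v)}-c_\beta,$$
where $d\widetilde V$ is the lifted volume element. For $w$ near
$0\in T_{y_i}M_i$, the value $u_i(\exp_{y_i}w)$ is given by the same integrals
over $T_{y_i}M_i$, with $|v|^2$ replaced by the squared lifted distance
$\widetilde d(w,v)^2$. In particular $u_i$ is smooth.

At $w=0$, the gradient of $\widetilde d(\cdot,v)^2/2$ is $-v$. Its Hessian is
$g+o(1)$, by the two-sided Hessian comparison. So the value, gradient and Hessian
of $u_i+c_\beta$ at $y_i$ converge to those of the Euclidean mollification of
$h_\infty$ at $0$. By (\ref{limit}), this mollification equals
$h_\infty+c_\beta$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
It is enough to show that, for any sequence as above, $x_i$ is the center of a
$(\Lambda,\zeta)$-neck when $i$ is large. Put $\varrho=\sqrt{2u_i}$. By Lemma
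\ref{smooth}, $\varrho-r\to0$ and $|\nabla\varrho|\to1$. The level surfaces of
$\varrho$ have principal curvatures $(1+o(1))\varrho^{-1}$. By the Gauss formula,
their intrinsic curvature is $(1+o(1))\varrho^{-2}$.

Let $\Sigma_i$ be the component of the level surface through $x_i$. Its geodesics
from $x_i$ stay in $\hat B(x_i,4)$ up to length $7/2$, and they stop minimizing
at length at most $\pi+o(1)$. Hence $\Sigma_i$ is compact. It is two-sided in an
orientable manifold and has positive curvature, so it is a sphere.

Move $\Sigma_i$ by the flow of $\nabla\varrho/|\nabla\varrho|^2$ through the
range $|\log\varrho|\le\Lambda+1$. The trajectories stay in $U_i$. By the
Bonnet--Myers and Gauss--Bonnet theorems, each level sphere so obtained satisfies
$${\rm diam}\le(\pi+o(1))\varrho,\qquad {\rm area}=(4\pi+o(1))\varrho^2.$$
By Lemma \ref{smooth} and the first variation formula, $r$ is strictly increasing
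along the trajectories. So the levels of $t$ in $(-\Lambda,\Lambda)$ are
continuous graphs over $\Sigma_i$, and they fill the component $N$ of Definition
\ref{neck}. Since $\varrho-r\to0$, the diameter bound gives (a). The area formula
and the coarea formula give (b).
\end{proof}

\section{Proof of Theorem \ref{main}}

We use the following theorem of Cheeger and Gromov \cite[Theorem 0.1]{CG2}. We
write $i_x$ for the injectivity radius at $x$.

\begin{theo}\label{CG}
There are $c_1(n),c_2(n)>0$ with the following property. Every complete $M^n$ has
an open subset $M_F$ with an $F$-structure of positive rank, such that the orbit
of $x$ has diameter at most $c_1i_x$. The set $M_F$ contains every point $x$ such
that $|K|^{1/2}i_x<c_2$ on $B(x,i_x/c_2)$.
\end{theo}

We also use that a compact orientable $3$-manifold with an $F$-structure of
positive rank and saturated boundary is a graph manifold bounded by tori
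(cf. \cite{CG1,Ro}). The next proposition supplies the collapsing.

\begin{prop}\label{ends}
There is $\epsilon_0>0$ with the following property. Let $(M^3,g)$ be complete
and orientable, with $A(M,g)\le\epsilon_0$. Then for large $R$, the set $\{r>R\}$
is the disjoint union of finitely many ends homeomorphic to $S^2\times(R,\infty)$
and an open set $M'$ with
$$\int_{M'}r^{-3}\,d\vol<\infty.$$
\end{prop}

We keep the notation of Section 3, with $\epsilon=2\epsilon_0$. Put
$\eta_0=\eta(1,1)$ and assume $\epsilon\le\eta_0$. A \textit{tube} is a component
of the union of all $(1,1)$-necks whose centers satisfy $t\ge t_0$.

\begin{lem}\label{tube}
Each tube $Z$ is homeomorphic to $S^2\times(\alpha_Z,\beta_Z)$, with $t$ as the
second coordinate. If $\beta_Z<\infty$, there is $y_Z\in Z$ with
$$t(y_Z)>\beta_Z-\tfrac12,\qquad m(\hat B(y_Z,11))\ge\eta_0.$$
The balls $\hat B(y_Z,11)$ have universally bounded overlap. Only finitely many
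tubes meet a given compact set.
\end{lem}

\begin{proof}
Each level sphere of a neck is a compact component of a level set of $t$, and it
has product neighborhoods. So the level spheres in $Z$ form a connected Hausdorff
$1$-manifold on which $t$ is a local homeomorphism. Hence they form an interval,
and $Z$ is a product.

Let $\beta_Z<\infty$, and choose $y_Z\in Z$ with $t(y_Z)>\beta_Z-1/2$. It is not
the center of a $(1,1)$-neck, since that neck would prolong $Z$. On the other
hand, $\hat B(y_Z,11)$ contains a $(1,1)$-neck of $Z$, whose $\nu$-measure is at
least $8\pi-1>1$. The lower bound for $m$ now follows from Proposition
\ref{level}. Necks in different tubes are disjoint, so the last two statements
follow from (\ref{doubling}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{ends}]
Below, $c\in(0,1)$ and $C$ denote universal constants. Let $\zeta_1\in(0,1]$ be
chosen later, put $\eta_1=\eta(20,\zeta_1)$, and assume
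$\epsilon\le\min\{\eta_1,1/600\}$. Put $t_1=t_0+50$. We call $x$ \textit{fine} if
$t(x)\ge t_1$ and $x$ is the center of a $(20,\zeta_1)$-neck. Such a neck lies in
a tube. We write $Z[a,b]=Z\cap\{a\le t\le b\}$.

\textit{Step 1. The test function.} Fix $T>t_1$. Consider the tubes which contain
a fine point with $t\le T$, and let $k$ be their number. In each of them choose
two fine points, at heights $a\le b\le T$, such that all its fine points with
$t\le T$ have heights in $[a-1,b+1]$. We call $Z[a,b]$ a \textit{segment}. Note
that $(a-20,b+20)\subset(\alpha_Z,\beta_Z)$.

On each segment with $b-a\ge2$, let $\chi$ be the function of $t$ which is $1$ at
$a$ and $b$, is $0$ on $[a+1,b-1]$, and is linear in between. Put $\chi=1$
elsewhere. Let $\psi(t)$ rise linearly from $0$ to $1$ on $[t_0,t_0+1]$, equal
$1$ up to $T$, and fall linearly to $0$ on $[T,T+100]$. We apply (\ref{identity})
to $\varphi=\chi\psi$.

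Let $Y$ be the set of points with $t_1\le t\le T$ whose $\hat d$-distance from
every segment exceeds $30$. Write $k=k'+k''$, where $k'$ counts the tubes with
$\beta_Z\le T+30$.

\textit{Step 2. Lower bounds.} No point of $Y$ is fine. So by Proposition
\ref{level},
$$m(\hat B(x,30))>\eta_1\nu(\hat B(x,30)),\quad\forall~x\in Y.$$
On these balls $\varphi\ge1/2$. Take a maximal $60$-separated subset of $Y$. The
balls of radius $30$ about its points are disjoint, and those of radius $60$
cover $Y$. By (\ref{doubling}),
\begin{align}\label{low1}
\int\varphi\,dm\ge c\,\eta_1\nu(Y).
\end{align}

The $11$-neighborhood of a segment $Z[a,b]$ lies in $Z[a-11,b+11]$, which
contains none of the points given by Lemma \ref{tube}. Thus $\varphi\ge1/2$ on
$\hat B(y_Z,11)$ for each of the $k'$ tubes. By the same lemma,
\begin{align}\label{low2}
\int\varphi\,dm\ge c\,\eta_0k'.
\end{align}

\textit{Step 3. Upper bound.} We split the right side of (\ref{identity}) into
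three parts. The part $\{t\le t_1\}$ contributes at most a constant $C_0$, which
depends on $M$ but not on $T$.

On $\{T<t<T+100\}$ we have $3\epsilon\varphi+\varphi'\le-1/200$. Each of the
$k''$ tubes has a whole $(1,1)$-neck in this region. So this part contributes at
most $-k''/200$.

On $\{t_1\le t\le T\}$, the derivative $\varphi'$ vanishes outside the segments.
By Definition \ref{neck}(b), a segment contributes to $\int\varphi'd\nu$ either
$0$ or
$$\nu(Z[b-1,b])-\nu(Z[a,a+1])\le2\zeta_1.$$
A point of this region with $\varphi>0$ either belongs to $Y$, or lies within
distance $35$ of one of the boundary spheres of the $k$ segments. So the integral
of $\varphi$ over the region is at most $\nu(Y)+Ck$. Altogether,
\begin{align}\label{up}
\int\varphi\,dm\le C_0+3\epsilon\,\nu(Y)+(C\epsilon+2\zeta_1)k-\frac{k''}{200}.
\end{align}

\textit{Step 4. Conclusion.} By (\ref{low1}), (\ref{low2}) and (\ref{up}), with a
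smaller $c$,
$$c\big(\eta_1\nu(Y)+\eta_0k\big)\le C_0+3\epsilon\,\nu(Y)+(C\epsilon+2\zeta_1)k.$$
Choose $\zeta_1=c\eta_0/8$, which fixes $\eta_1$. Then choose $\epsilon$ so small
that also $3\epsilon\le c\eta_1/2$ and $C\epsilon\le c\eta_0/4$. These choices
are universal. We conclude that $\nu(Y)$ and $k$ are bounded independently of $T$.

Hence only finitely many tubes contain fine points. Take $t_2>t_1$ larger than
all their finite endpoints $\alpha_Z,\beta_Z$. Those with $\beta_Z=\infty$ meet
$\{t>t_2\}$ in open and closed subsets, and these are the spherical ends. Any
other point with $t_2+31<t\le T$ belongs to $Y$. Letting $T\to\infty$, we get
$\nu(M')<\infty$ for $R\ge e^{t_2+31}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (iv)$\Rightarrow$(iii) is Proposition \ref{exist}. The choice
$\kappa(s)=1/\log(e+s)$ gives (iii)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) is
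obvious.

Assume (i), and apply Proposition \ref{ends}. Since $\nu(M')<\infty$,
$$r(x)^{-3}\,\vol\,B(x,r(x)/2)\to0\quad\text{as }x\to\infty\text{ in }M'.$$
By (\ref{curv}) and the Rauch comparison theorem, $i_x/r(x)\to0$. So Theorem
\ref{CG} gives an $F$-structure of positive rank on a neighborhood of the far
part of $M'$, with orbits of diameter $o(r)$.

Average a smooth approximation of $r$ over the local torus actions, as in
\cite{CG1}. We obtain a smooth function $w$ on the far part of $M'$ which is
constant on orbits and satisfies $w/r\to1$. For large regular values
$s_j\nearrow\infty$, the sets $\{s_j\le w\le s_{j+1}\}$ are compact and
saturated. Hence they are graph manifolds bounded by tori, and each of them splits
into finitely many blocks.

Each of the remaining ends is diffeomorphic to the end of $\R^3$, because smooth
structures are unique in dimension three. By Lemma \ref{Rn}, it is also a union
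of blocks outside a compact set. Finally, every diffeomorphism of $T^2$ is
isotopic to an affine one. This proves (iv).
\end{proof}

Corollary \ref{gap} is the implication (i)$\Rightarrow$(ii).

\begin{rem}\label{example}
Let $M$ be an infinite connected sum of copies of a closed orientable hyperbolic
$3$-manifold $H$. Then every complete metric on $M$ has $A>\epsilon_0$.

Indeed, simplicial volume is subadditive under gluing along tori and vanishes on
blocks \cite{G2}. So (iv) would give an exhaustion of $M$ by compact domains of
bounded relative simplicial volume. But for each $k$, a large domain has a degree
one map to $\#_kH$ which collapses its boundary. Its simplicial volume is
therefore at least $k\|H\|$, and $\|H\|>0$.
\end{rem}

\section{Proof of Theorem \ref{euclid}}

We apply the construction of Proposition \ref{exist} to the decomposition in
Lemma \ref{Rn}, and use the freedom that remains in it.

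\begin{proof}[Proof of Theorem \ref{euclid}]
Start from $M_0=V_0$, and complete each $V_j$ before beginning $V_{j+1}$. The
metric is assembled from the cylinders of Lemma \ref{cylinder}, the pieces
$P\times T^{n-2}$ of Lemma \ref{pants}, and the caps of Lemma \ref{cap}. They are
arranged in a tree, so the entrance of each piece separates it from $p$. We make
two further choices.

First, number the pieces $P\times T^{n-2}$ in the order of construction,
including those inside Lemma \ref{block}. In the $l$-th one, give $T^{n-2}$ a
flat metric of volume $2^{-l}$. Lemma \ref{cylinder} allows this.

Second, when $V_j$ is completed, let $d_j\ge1$ bound the diameters of $V_j$ and
of its boundary torus. Attach a flat product cylinder of length $j^2d_j$ before
going on.

The resulting metric is complete and satisfies (\ref{decay}). With
$\lambda_j=jd_j$, the second choice gives (ii).

To prove (i), let $\Omega_l$ consist of the $l$-th piece $P\times T^{n-2}$ and
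the cylinders and caps which follow it before another such piece begins. These
compact sets cover $\R^n$ outside a compact set. Let $\rho_1$ and $f_1$ be the
numbers in the proof of Lemma \ref{pants} for the $l$-th piece. We have
$r\ge\rho$ on its annular part. By (\ref{f}), this part meets $B(p,s)$ in a set
of volume at most $C2^{-l}(1+s)^2$.

The rest of $\Omega_l$ meets $B(p,s)$ only if $s\ge\rho_1$, and then
$f_1\le1+s$. Its flat part in $P\times T^{n-2}$ has volume at most
$24f_1^22^{-l}$. The two exits have volume $4f_12^{-l}$, which exceeds the
entrance volume $2\pi2^{-l'}$ of any later piece. By Lemmas \ref{cylinder} and
\ref{cap}, all cross-sections of the following cylinders and caps have volume at
most $4f_12^{-l}$. Those which meet $B(p,s)$ lie within distance $s$ of the
exits. Hence
$$\vol(\Omega_l\cap B(p,s))\le C\,2^{-l}(1+s)^2,$$
where $C$ does not depend on $l$ or $s$. Each $\Omega_l$ has finite volume, so
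dominated convergence gives
$$\lim_{s\to\infty}s^{-2}\,\vol\,B(p,s)=0.$$

Finally, suppose that $\kappa(s)\to0$. Then $A(\R^n,g)=0$. If $g$ had a cone
structure at infinity, the cone would be a half-line by (ii). The end of $\R^n$
is simply connected for $n\ge3$, so this contradicts \cite[Theorem A]{PT}.
\end{proof}

\end{document}
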